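\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Fq{{\mathbb F}_q}
\def\OO{{\mathcal O}}
\def\BB{{\mathcal B}}
\def\LL{{\mathcal L}}
\def\pp{{\mathfrak p}}
\def\EE{{\mathbb E}}
\def\GL{{\mathrm{GL}}}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sur}{Sur}
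\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title[Prescribed columns and the linear AFL]{Matrices with prescribed columns and\\ the linear arithmetic fundamental lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We count lattices over a non-archimedean local field that are stable under two quadratic orders. Our main result is the linear arithmetic fundamental lemma for the unit element of the Hecke algebra of $\GL_{2n}$, for every $n$, both in the form conjectured by Li and in the biquadratic form conjectured by Howard and Li. It expresses an intersection number in Lubin--Tate space as the derivative of an orbital integral. We also prove the biquadratic Guo--Jacquet fundamental lemma for the unit element, and obtain Guo's theorem as a special case. There is no restriction on the characteristic or the residue characteristic. The proofs use a double count that turns integrals of resultants into counts of matrices with prescribed columns.
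\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Let $F$ be a non-archimedean local field with ring of integers $\OO$, uniformizer $\pi$, valuation $v$ and residue field $\Fq$. Let $K_1$ be the unramified quadratic extension of $F$ and let $K_2$ be any separable quadratic field extension. Put $K_0=F\times F$, and let $K_3\subset K_1\otimes K_2$ be the subalgebra fixed by the product of the two conjugations. Thus $K_3$ is split if $K_2\cong K_1$, and is a ramified field otherwise. Write the maximal order of $K_i$ as $\OO_i=\OO[\zeta_i]$, where $\zeta_0=(1,0)$ and $\zeta_3=\zeta_1\otimes\zeta_2+\bar\zeta_1\otimes\bar\zeta_2$, and set
\[
s(T)=(T-\zeta_3)(T-\bar\zeta_3)\in\OO[T].
\]

Suppose $K_1$ and $K_2$ are embedded in a central simple $F$-algebra of degree $2n$. The element $w=\zeta_1\zeta_2+\bar\zeta_2\bar\zeta_1$ commutes with both fields, and its reduced characteristic polynomial is the square of a monic polynomial $P$, the \emph{invariant} of the pair. We call a monic polynomial $P\in\OO[T]$ \emph{regular} if it is separable and coprime to $s$. For such $P$ put
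\[
R=\OO[T]/(P),\qquad L=F[T]/(P),\qquad \nu(P)=v(\Res(P,s)).
\]
We write $w$ for the class of $T$ and abbreviate $s(w)$ to $s$. Let $\Gamma\subset L^\times$ be the group generated by one uniformizer of each field factor of $L$, and let $\ell$ denote length over $\OO$.

\begin{definition}\label{def:orb}
Let $P$ be regular of degree $n$. If some pair of embeddings $K_1,K_2\to\mathrm M_{2n}(F)$ has invariant $P$, let $\Orb_1(P)$ be the number of $\Gamma$-orbits of lattices in $F^{2n}$ stable under both $\OO_1$ and $\OO_2$. Otherwise put $\Orb_1(P)=0$. Define
\[
\Orb_0(P;t)=\sum t^{\ell(M_+/M_-)},
\]
where the sum is over the $\Gamma$-orbits of pairs of $R$-stable lattices in $L$ with $sM_+\subseteq M_-\subseteq M_+$.
\end{definition}

These are the orbital integrals of the unit element of the spherical Hecke algebra attached to the pairs $(K_1,K_2)$ and $(K_0,K_3)$. The complex parameter of the second integral corresponds to $t$, with central point $t=-1$.

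\begin{example}\label{eg:maximal}
Suppose $L$ is a field of residue degree $f$ over $F$ and $R$ is its maximal order. Then $\Orb_0(P;t)=1+t^f+t^{2f}+\cdots+t^{\nu(P)}$.
\end{example}

Now let $\mathbb X$ be the formal $\OO$-module of dimension one and height $2n$ over $\overline{\mathbb F}_q$. Its endomorphism ring is the maximal order of a division algebra $D$ of degree $2n$, and its Lubin--Tate deformation space is regular of dimension $2n$. An embedding $K_i\to D$ makes $\mathbb X$ a formal $\OO_i$-module, whose deformations form a closed formal subscheme $\mathcal Z_i$ of dimension $n$. If a pair of embeddings $K_1,K_2\to D$ has regular invariant $P$, then $P$ is irreducible and $\mathcal Z_1\cap\mathcal Z_2$ is Artinian. Its length depends only on $P$ (see Theorem~\ref{thm:li}), and we denote it by $\Int(P)$. This paper concerns the following problem.

\begin{problem}\label{prob:main}
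Express $\Orb_1(P)$ and $\Int(P)$ in terms of $\Orb_0(P;t)$.
\end{problem}

We first review what has been conjectured and proved. For $K_2\cong K_1$, the identity $\Orb_1(P)=\Orb_0(P;-1)$ is the Guo--Jacquet fundamental lemma, which Guo~\cite{Guo} deduced from the fundamental lemma for base change. In the same setting Li~\cite{Li} found an integral formula for $\Int(P)$ and stated the \emph{linear arithmetic fundamental lemma}, which predicts that $\Int(P)$ is given by the derivative of $\Orb_0(P;t)$ at $t=-1$. This is the analogue for $\GL_{2n}$ of Zhang's arithmetic fundamental lemma for unitary groups~\cite{Zhang}. The case $n=1$ comes down to a computation of Gross~\cite{Gross}, and Li~\cite{Li4} proved the case $n=2$.

Howard and Li~\cite{HL} extended the integral formula and both identities to ramified $K_2$. These \emph{biquadratic} conjectures were proved for $n=1$ in~\cite{HL}. Li~\cite{LiBi} proved them for $n=2$, and proved the first one for special families of orbits in higher rank. Li and Mihatsch~\cite{LM} formulated the arithmetic conjecture for other isogeny classes and reduced it to the basic class considered here. To our knowledge, the arithmetic conjecture was open for every $n\geq3$, even for $K_2\cong K_1$, and so was the biquadratic fundamental lemma.

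We prove both identities for all $n$, all $F$ and all $K_2$.

\begin{theorem*}[Theorem~\ref{thm:fl} below]
For every regular $P$ we have $\Orb_1(P)=\Orb_0(P;-1)$.
\end{theorem*}

\begin{theorem*}[Theorem~\ref{thm:afl} below]
Let $P$ be the regular invariant of a pair of embeddings into $D$, and let $f$ be the residue degree of $L$ over $F$. Then
\[
f\cdot\Int(P)=\frac{d}{dt}\Orb_0(P;t)\Big|_{t=-1}.
\]
\end{theorem*}

The factor $f$ reflects our normalizations. We compute $\Int(P)$ on a single Lubin--Tate space, and $f\cdot\Int(P)$ is the length of the intersection in the whole Rapoport--Zink space modulo $\Gamma$. The conjectures have also been stated for arbitrary spherical Hecke functions, and we do not prove those more general versions.

The method has parallels in the work of Ram~\cite{Ram} on matrices over $\Fq$ with prescribed columns in a conjugacy class. He counts pairs consisting of an operator and a subspace in two ways, which trades extensions of one partial map for restrictions of one operator. He then splits off the operator part of the partial map with Hall polynomials. We make two analogous moves over $\OO$, where the prescribed datum is the composite of a matrix with a map onto a finite module. The double count turns the integral of an inverse resultant into a sum over the lattices containing a fixed lattice, each weighted by a count of matrices with prescribed columns. Splitting off the prescribed part and letting the size of the matrices tend to infinity gives a recursion on $\nu(P)$, which proves the first theorem. For the second we keep the size equal to $\deg P$. The sum then cancels except for a boundary term, and the boundary term is the derivative.

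Several ideas are borrowed. Counting surjections onto a finite module, and inverting such counts by a M\"obius function, is the moment method of Wood~\cite{Wood} and Sawin and Wood~\cite{SW}. Cheong and Yu~\cite{CY} applied it to polynomials in a random $p$-adic matrix, and Shen and Van Peski~\cite{SVP} related eigenvalue statistics of such matrices to lattice counts. Yun~\cite{Yun} related orbital integrals to the ideals of $R$. The description of a pair by the elements $w$ and $z$ below is due to Howard and Li, and a more general form of the product formula~\eqref{eq:descent} is in~\cite{LM}. The only geometric input is the integral formula of~\cite{Li,HL}.

Section~\ref{sec:prelim} describes the lattices attached to a pair, rewrites $\Orb_0$ with invariant flag generating functions, and proves two lemmas on resultants and integration. Section~\ref{sec:extensions} contains the counts of matrices with prescribed columns. They are applied in Section~\ref{sec:applications} to prove the two theorems. Section~\ref{sec:conclusion} lists some remaining questions.

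\section{Preliminaries}\label{sec:prelim}
Put $u=q^{-1}$ and $|x|=u^{v(x)}$. We write $(u;u)_k=\prod_{j=1}^k(1-u^j)$ and $c_k=(u;u)_k$. The set of surjective homomorphisms from $M$ to $N$ is $\Sur(M,N)$, and $N[\pi]$ is the kernel of $\pi$ on $N$. A \emph{Haar} element of a lattice, or of a coset of a lattice, is distributed according to the translation-invariant probability measure.

\subsection{Pairs of quadratic orders}
For $i\in\{0,1\}$ put $i'=3-i$, and let $\BB_i$ be the free product of the $\OO$-algebras $\OO_i$ and $\OO_{i'}$. Write $x=\zeta_i$ and $y=\zeta_{i'}$, and set
\[
w=xy+\bar y\bar x,\qquad z=xy-yx.
\]
A direct computation (see~\cite{HL}) shows that $w$ is central and that
\begin{equation}\label{eq:relations}
zx=\bar xz,\qquad zy=\bar yz,\qquad z^2=s(w),\qquad (x-\bar x)y=w+z-(\tr y)\bar x.
\end{equation}
Since $x-\bar x$ is a unit, the last relation recovers $y$. It follows that $\BB_i=\OO_i[w]\oplus\OO_i[w]z$, with multiplication determined by the first and third relations. In particular $z\BB_i$ is a two-sided ideal, and
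\[
\bar\BB_i:=\BB_i/z\BB_i\cong\OO_i\otimes\OO_3
\]
is a finite product of discrete valuation rings. For a $\BB_i$-module $M$ we write $\bar M=M/zM$.

The two algebras agree after an unramified extension of scalars. Let $\xi$ denote $\zeta_1$ regarded as a scalar. The substitutions $\zeta_1=(\xi-\bar\xi)\zeta_0+\bar\xi$ and $\zeta_3=(\xi-\bar\xi)\zeta_2+\bar\xi\tr\zeta_2$ give an isomorphism
\begin{equation}\label{eq:basechange}
\OO_1\otimes\BB_1\cong\OO_1\otimes\BB_0
\end{equation}
that matches the two free factors and preserves $w$.

\begin{definition}
A \emph{$\BB_i$-lattice of rank $n$} is a $\BB_i$-module that is free of rank $n$ over $\OO_i$ and over $\OO_{i'}$. Its invariant is the characteristic polynomial of $w$ over $\OO_i$, which lies in $\OO[T]$.
\end{definition}

Let $P$ be regular. Then $\BB_i\otimes_{\OO[w]}L$ is a quaternion algebra over $L$, and a lattice with invariant $P$ spans a module over this algebra that is free of rank two over $L$. Such a module $V_i(P)$ exists precisely when the algebra is split. It is then unique up to isomorphism, with endomorphism ring $L$. For irreducible $P$, the module $V_1(P)$ exists if and only if $s$ is a norm from $K_1\otimes L$, that is, if and only if $\nu(P)$ is even. In particular, $\nu(P)$ is odd for a pair of embeddings into a division algebra.

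Let $\LL_i(P)$ be the set of $\BB_i$-stable lattices in $V_i(P)$, and let it be empty if $V_i(P)$ does not exist. It consists of finitely many $\Gamma$-orbits, because every member lies within a bounded distance of a lattice stable under the maximal order of $L$. Since $z^2=s$, each $M\in\LL_i(P)$ satisfies $\ell(\bar M)=\nu(P)$.

A $\BB_0$-module decomposes as $M_+\oplus M_-$ with $M_+=\zeta_0M$, and $z$ interchanges the summands. We take $V_0(P)=L\oplus L$ with
\begin{equation}\label{eq:model}
z=\begin{pmatrix}0&1\\ s&0\end{pmatrix},\qquad
\zeta_3=\begin{pmatrix}w&1\\ -s&\tr\zeta_3-w\end{pmatrix}.
\end{equation}
Then $\LL_0(P)$ is the set of pairs $(M_+,M_-)$ in Definition~\ref{def:orb}. It contains the lattice $(R,R)$.

For a finite $\bar\BB_i$-module $C$, put $\chi(C)=(-1)^{\ell(C_+)}$ if $i=0$ and $\chi(C)=1$ if $i=1$. This sign is multiplicative in short exact sequences. For a $\BB_0$-lattice $M$, Equation~\eqref{eq:relations} gives
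\begin{equation}\label{eq:sign}
\bar M_+=M_+/zM_-\cong M/\OO_3M_-.
\end{equation}
Define
\[
I_i(P)=\sum_{M\in\Gamma\backslash\LL_i(P)}\chi(\bar M).
\]
Then $I_1(P)=\Orb_1(P)$ and $I_0(P)=\Orb_0(P;-1)$.

\subsection{Invariant flags}
Let $C$ be a finite $\OO_3$-module. Its invariant flag generating function is the symmetric function $\mathsf F_C$ in which the coefficient of $m_\lambda$ counts the flags of submodules with successive quotients of lengths $\lambda_1,\lambda_2,\ldots$. It is a product of modified Hall--Littlewood functions, one for each maximal ideal of $\OO_3$; compare~\cite[Sec.~2]{Ram} and~\cite[Ch.~II--III]{Mac}. Since $\OO[w]/(s)\cong\OO_3$, we have
\begin{equation}\label{eq:hall}
\Orb_0(P;t)=\sum_{M}\sum_{a=0}^{\nu(P)}t^a\,\langle\mathsf F_{M/sM},h_ah_{\nu(P)-a}\rangle,
\end{equation}
where $M$ runs over the $\Gamma$-orbits of $R$-stable lattices in $L$. The proofs use only the following consequence of the symmetry of $\mathsf F_C$.

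\begin{lemma}\label{lem:odd}
If $C$ is a finite $\OO_3$-module of odd length, then $\sum_{C'\subseteq C}(-1)^{\ell(C')}=0$, where the sum is over all submodules.
\end{lemma}
\begin{proof}
The module $C$ is isomorphic to its Pontryagin dual. Hence it has as many submodules of length $a$ as of length $\ell(C)-a$.
\end{proof}

\subsection{Resultants and integration}
The next lemma writes an inverse resultant as a sum over lattices.

\begin{lemma}\label{lem:res}
Let $P$ be regular and $M^0\in\LL_i(P)$. If $M$ is a $\BB_i$-lattice whose invariant $Q$ is coprime to $P$, then
\[
|\Res(P,Q)|^{-1}=\#\Hom_{\BB_i}(M,V_i(P)/M^0)=\sum_{\substack{M'\in\LL_i(P)\\ M'\supseteq M^0}}\#\Sur(M,M'/M^0).
\]
\end{lemma}
\begin{proof}
The second equality sorts homomorphisms by their image. For the first, consider the difference map
\[
\partial:\Hom_{\OO_i}(M,M^0)\oplus\Hom_{\OO_{i'}}(M,M^0)\to\Hom_{\OO}(M,M^0)
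\]
between free $\OO$-modules of equal rank. The module $M$ is free over each of the three rings, so the group to be counted is the kernel of $\partial\otimes F/\OO$. Its order is $|\det\partial|^{-1}$.

If $M$ has rank $k$, then the source and the target of $\partial$ are both isomorphic to $(M^0)^{2k}$, functorially in $M^0$. So $|\det\partial|$ does not depend on the choice of $M^0$ in $\LL_i(P)$. By~\eqref{eq:basechange} we may extend scalars and assume that $i=0$ and $M^0=(R,R)$. By~\eqref{eq:model}, a homomorphism $(\phi_+,\phi_-)$ is then determined by $\phi_+$ through $\phi_-=\phi_+\circ z$, and
\begin{equation}\label{eq:plus}
\Hom_{\BB_0}(M,V_0(P)/M^0)=\Hom_{\OO[w]}(M_+,L/R).
\end{equation}
The ring $R$ is self-dual over $\OO$, so $L/R\cong\Hom_\OO(R,F/\OO)$. The right side of~\eqref{eq:plus} is therefore dual to $M_+/P(w)M_+$, which has order $|\Res(P,Q)|^{-1}$.
\end{proof}

An $\OO$-linear isomorphism $g:\OO_i^n\to\OO_{i'}^n$ defines a $\BB_i$-lattice $M_g$, and every lattice of rank $n$ arises in this way. Let $P_g$ be its invariant, which is regular for almost all $g$.

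\begin{definition}
Let $\mu_{i,n}$ be the measure on the set of these isomorphisms given by
\[
d\mu_{i,n}(g)=\frac{dg}{\vol\GL_n(\OO_i)\,\vol\GL_n(\OO_{i'})}.
\]
Here $dg$ and the two volumes refer to the Haar probability measures on the ambient modules of matrices.
\end{definition}

The following is a form of the Weyl integration formula. What matters is that the density does not depend on $i$.

\begin{lemma}\label{lem:weyl}
There is a positive function $\omega$ on the regular polynomials such that
\[
\int\Psi(M_g)\,d\mu_{i,n}(g)=\int_{\deg Q=n}\omega(Q)\sum_{M\in\Gamma\backslash\LL_i(Q)}\Psi(M)\,dQ
\]
for $i=0,1$ and every bounded measurable isomorphism invariant $\Psi$. Here $dQ$ is Haar measure on the coefficients of $Q$.
\end{lemma}
\begin{proof}
Let $\mathbf G_i$ be the $\OO$-scheme of isomorphisms $g$. On it acts the smooth group scheme $\mathbf H_i$ with $\mathbf H_i(\OO)=\GL_n(\OO_i)\times\GL_n(\OO_{i'})$. Choose nowhere vanishing invariant top forms $\alpha_i$ on $\mathbf G_i$ and $\beta_i$ on $\mathbf H_i$, defined over $\OO$. Then $\mu_{i,n}$ is $|\alpha_i|$ divided by the $|\beta_i|$-volume of $\mathbf H_i(\OO)$.

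Let $Q$ be regular and put $L_Q=F[T]/(Q)$. The geometric fibre of $g\mapsto P_g$ over $Q$ is one $\mathbf H_i$-orbit, whose stabilizer is the torus with $F$-points $L_Q^\times$. The lattices $(R,R)$ give a section of this map for $i=0$. So the map is smooth along the fibre for $i=0$, and by~\eqref{eq:basechange} also for $i=1$. Fix an invariant top form $\tau$ on the torus. On the fibre we have
\[
\alpha_i/dQ=j_i(Q)\cdot\beta_i/\tau
\]
for a nonzero constant $j_i(Q)$. The isomorphism~\eqref{eq:basechange} identifies the two schemes, the two groups, the two maps and the two stabilizers over $\OO_1$. It matches the forms $\alpha_i$, and also the forms $\beta_i$, up to units. Hence $|j_0(Q)|=|j_1(Q)|$.

The $\mathbf H_i(\OO)$-orbits of integral points in the fibre correspond to the isomorphism classes in $\LL_i(Q)$. The class of $M$ contributes $|j_i(Q)|\Psi(M)/\vol_\tau(\Aut M)$ to the fibre integral. If $U_Q$ is the maximal compact subgroup of $L_Q^\times$, then this class consists of $[U_Q:\Aut M]$ orbits of $\Gamma$. The lemma follows with $\omega(Q)=|j_0(Q)|/\vol_\tau(U_Q)$.
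\end{proof}

\section{Matrices with prescribed columns}\label{sec:extensions}
\subsection{The double count}
Let $A$ be one of the rings $\OO_0,\ldots,\OO_3$ and let $N$ be a finite $A$-module. For a maximal ideal $\pp$ of $A$, put $u_\pp=1/\#(A/\pp)$ and $d_\pp=\dim_{A/\pp}N/\pp N$. Define
\[
\gamma_n(A,N)=\prod_\pp\frac1{(u_\pp;u_\pp)_{n-d_\pp}},
\]
read as $0$ if some $d_\pp$ exceeds $n$. By Nakayama's lemma,
\[
\#\Sur_A(A^n,N)=(\#N)^n\,\vol\GL_n(A)\,\gamma_n(A,N).
\]

Now let $N$ be a finite $\BB_i$-module. A surjection $M_g\to N$ is a pair of surjections $\phi:\OO_i^n\to N$ and $\phi':\OO_{i'}^n\to N$, linear over the respective rings, such that $\phi'g=\phi$. We count the triples $(g,\phi,\phi')$ by fixing $\phi$ and $\phi'$ first. The condition $\phi'g=\phi$ prescribes each column of $g$ modulo $\ker\phi'$, so it defines a coset of measure $(\#N)^{-2n}$. Hence
\begin{equation}\label{eq:double}
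\int\Psi(M_g)\,\#\Sur(M_g,N)\,d\mu_{i,n}=\gamma_n(\OO_i,N)\,\gamma_n(\OO_{i'},N)\;\EE\big[\Psi(M_g)\mathbf 1_{g\text{ invertible}}\big].
\end{equation}
In the expectation, $(\phi,\phi')$ is uniform and $g$ is Haar in the corresponding coset.

\begin{proposition}\label{prop:moment}
The numbers $m_n(N)=\int\#\Sur(M_g,N)\,d\mu_{i,n}$ are bounded uniformly in $n$ and $N$. As $n\to\infty$ they converge to a positive limit $m_\infty$ that does not depend on $N$.
\end{proposition}
\begin{proof}
Let $d=\dim N/\pi N$, and suppose that $\phi$ and $\phi'$ exist, as they do for large $n$. Choose an $\OO$-basis of $\OO_i^n$ in which $\phi$ sends $d$ vectors to generators of $N$ and kills the others. Modulo $\pi$, the first $d$ columns of $g$ form a basis of a complement to the image of $\ker\phi'$. The other $2n-d$ columns are independent and uniform in that image, which has dimension $2n-d$. So $g$ is invertible with probability $c_{2n-d}$, and~\eqref{eq:double} gives
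\[
m_n(N)=c_{2n-d}\,\gamma_n(\OO_i,N)\,\gamma_n(\OO_{i'},N).
\]
Both assertions follow from this formula.
\end{proof}

\subsection{Splitting off the prescribed part}
Our next goal is to find the joint behaviour of $\bar M_g$ and a surjection onto $N$. The tool is the following form of Riedtmann's formula for Hall numbers. For $e\in\Ext^1(C,S)$, let $C_e$ denote the middle term of an extension representing $e$.

\begin{lemma}\label{lem:pushout}
Let $C$, $S$ and $K$ be finite $\bar\BB_i$-modules and let $\psi:K\to C$ be surjective. Then $\#\Sur(\ker\psi,S)$ is the average, over $e\in\Ext^1(C,S)$, of the number of surjections $K\to C_e$ that lift $\psi$.
\end{lemma}
\begin{proof}
A lift is surjective precisely when its restriction $\ker\psi\to S$ is surjective. A given map $\ker\psi\to S$ extends to a lift for exactly one class $e$, namely the pushout, and it then has $\#\Hom(C,S)$ extensions. Finally $\#\Hom(C,S)=\#\Ext^1(C,S)$ over a product of discrete valuation rings.
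\end{proof}

\begin{proposition}\label{prop:limit}
For a finite $\BB_i$-module $N$, put
\[
G_{i,n}(N;t)=\int\chi(\bar M_g)\,t^{\ell(\bar M_g)}\,\#\Sur(M_g,N)\,d\mu_{i,n}\in\mathbb R[[t]].
\]
There is a power series $Z_i(t)$ with $Z_i(0)>0$ such that, for every $N$,
\[
\lim_{n\to\infty}G_{i,n}(N;t)=\chi(\bar N)\,t^{\ell(\bar N)}\,Z_i(t)
\]
coefficient by coefficient.
\end{proposition}
\begin{proof}
For $\theta\in\Sur(M_g,N)$, let $K_\theta$ be the kernel of $\bar M_g\to\bar N$. Then
\[
\chi(\bar M_g)t^{\ell(\bar M_g)}=\chi(\bar N)t^{\ell(\bar N)}\cdot\chi(K_\theta)t^{\ell(K_\theta)}.
\]
It therefore suffices to show that, for each finite $\bar\BB_i$-module $C$, the quantity
\begin{equation}\label{eq:law}
\int\#\{\theta:K_\theta\cong C\}\,d\mu_{i,n}
\end{equation}
has a positive limit that does not depend on $N$.

Let $S$ be a finite $\bar\BB_i$-module and let $e\in\Ext^1(\bar N,S)$ have middle term $\bar N_e$. Put $N_e=N\times_{\bar N}\bar N_e$. A surjection $\theta$, together with a surjective lift $\bar M_g\to\bar N_e$, is the same as a surjection $M_g\to N_e$. Indeed, the image of the combined map surjects onto $\bar N_e$, and it contains the kernel $zN\times0$ of $N_e\to\bar N_e$ because it is stable under $z$. By Lemma~\ref{lem:pushout}, the integral
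\begin{equation}\label{eq:kmoment}
\int\sum_\theta\#\Sur(K_\theta,S)\,d\mu_{i,n}
\end{equation}
is the average of $m_n(N_e)$ over $e$. By Proposition~\ref{prop:moment} it is uniformly bounded and tends to $m_\infty$.

It remains to invert. For a semisimple module $S=\bigoplus_\pp(\bar\BB_i/\pp)^{k_\pp}$ put $\mu(S)=\prod_\pp(-1)^{k_\pp}u_\pp^{-\binom{k_\pp}2}$, where $u_\pp=1/\#(\bar\BB_i/\pp)$. By the $q$-binomial theorem, the sum $\sum_S\mu(S)\#\Sur(K',S)/\#\Aut S$ over the isomorphism classes of such $S$ equals $1$ if $K'=0$ and $0$ otherwise. Apply this to the kernel of each surjection $K\to C$ and use Lemma~\ref{lem:pushout}. The result is
\[
\mathbf 1_{K\cong C}\,\#\Aut C=\sum_S\frac{\mu(S)}{\#\Aut S}\cdot\frac1{\#\Ext^1(C,S)}\sum_{e\in\Ext^1(C,S)}\#\Sur(K,C_e).
\]
The series $\sum_S\mu(S)/\#\Aut S$ converges absolutely, with sum $\prod_\pp(u_\pp;u_\pp)_\infty$ by Euler's identity. Take $K=K_\theta$, sum over $\theta$ and integrate. Dominated convergence shows that~\eqref{eq:law} tends to $m_\infty\prod_\pp(u_\pp;u_\pp)_\infty/\#\Aut C$.
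\end{proof}

\subsection{A signed count}
We now fix the rank. Let $P$ be regular and irreducible of degree $n$, with $\nu(P)>0$, and put $M^0=(R,R)$. Then $P\equiv(T-c)^n$ modulo $\pi$ for some $c\in\OO$ with $s(c)\in\pi\OO$.

\begin{definition}
For $M'=(M_+,M_-)\in\LL_0(P)$ containing $M^0$, define
\[
W(M')=\int\chi(\bar M_g)\,\#\Sur(M_g,M'/M^0)\,d\mu_{0,n}.
\]
Let $\delta_\pm$ be the least integer $k\geq0$ with $(w-c)^k\in\pi M_\pm$.
\end{definition}

\begin{proposition}\label{prop:signed}
The difference $j=\delta_--\delta_+$ is $0$, $1$ or $2$, and $j=2$ occurs only if $K_3$ is a field. There are numbers $\kappa(\delta,j)$, not depending on $M'$, such that
\[
W(M')=(-1)^{\ell(M_+/M_-)}\,\kappa(\delta_-,j).
\]
They satisfy $\kappa(0,0)=1$, and $\kappa(\delta,1)=\kappa(\delta,0)$ for $\delta\geq1$.
\end{proposition}
\begin{proof}
Write $\delta=\delta_-$ and $N=M'/M^0$, so that $N_\pm=M_\pm/R$. Multiplication by $\pi$ identifies $N_\pm[\pi]$ with the ideal of $R/\pi R$ generated by $(w-c)^{\delta_\pm}$. Hence $N_\pm$ needs $n-\delta_\pm$ generators, and $\gamma_n(\OO_0,N)=1/(c_{\delta_+}c_\delta)$.

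Let $N^1$ be the $\OO_3$-span of the summand $N_-$. By~\eqref{eq:model} we have $N^1\cong\OO_3\otimes N_-$ and $N/N^1=M_+/M_-$, with $\zeta_3$ acting on the quotient as $w$. Therefore
\[
U:=N[\pi]/N^1[\pi]\cong N_+[\pi]/N_-[\pi]
\]
is a cyclic $\OO_3/\pi$-module of length $j$, supported at $\pp=(\pi,\zeta_3-c)$. This proves the first assertion. The submodule $N^1[\pi]$ is free over the self-injective ring $\OO_3/\pi$, so $N[\pi]\cong(\OO_3/\pi)^{n-\delta}\oplus U$. Comparing socles gives
\begin{equation}\label{eq:gamma3}
\gamma_n(\OO_3,N)=(1-u^\delta)^{\min(j,1)}\,\gamma_\delta(\OO_3,0).
\end{equation}

We next evaluate the expectation in~\eqref{eq:double}. Put $\Lambda=\OO_3^n$ and $K=\ker\phi'$, and write $g=(g_+,g_-)$ with $g_\pm:\OO^n\to\Lambda$. For a nonzero divisor $b\in K_3$, let $\eta(b)=\pm1$ be the character that equals $(-1)^{\ell(\OO_3/b)}$ on $\OO_3$. It is trivial on $F^\times$. By~\eqref{eq:sign} we have $\chi(\bar M_g)=\eta(\det g_-)$, where $g_-$ is viewed as a square matrix over $\OO_3$.

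Choose bases so that $n-\delta_\pm$ columns of $g_\pm$ map to the generators of a cyclic decomposition of $N_\pm$, and condition on these columns. The other $\delta_\pm$ columns of $g_\pm$ are Haar in $K$. As in Proposition~\ref{prop:moment}, the map $g$ is invertible precisely when these free columns form a basis of $K/(K\cap\pi\Lambda)$. If the free columns of $g_-$ are linearly independent there, then those of $g_+$ complete them to a basis with probability $c_{\delta_+}$.

Let $\Lambda^1$ be the preimage of $N^1$ in $\Lambda$. It has colength $\ell(M_+/M_-)$. The conditioned columns $v_k$ of $g_-$ map to the generators of a decomposition $N^1\cong\bigoplus_k\OO_3/\pi^{e_k}$ with all $e_k\geq1$. Hence there is a submodule $\Lambda^2\cong\OO_3^\delta$ with
\[
\Lambda^1=\bigoplus_k\OO_3v_k\oplus\Lambda^2,\qquad K=\bigoplus_k\pi^{e_k}\OO_3v_k\oplus\Lambda^2.
\]
The components in $\Lambda^2$ of the free columns of $g_-$ form a Haar matrix $Y\in\mathrm M_\delta(\OO_3)$, and
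\[
\eta(\det g_-)=(-1)^{\ell(M_+/M_-)}\,\eta(\det Y).
\]
Moreover $K/(K\cap\pi\Lambda^1)=\Lambda^2/\pi\Lambda^2$, and division by $\pi$ identifies its submodule $(K\cap\pi\Lambda)/(K\cap\pi\Lambda^1)$ with $U$. Thus $K/(K\cap\pi\Lambda)=(\OO_3/\pi)^\delta/U$. Up to $\GL_\delta(\OO_3)$ the submodule $U$ is determined by $j$. So we may define
\[
e(\delta,j)=\EE\big[\eta(\det Y)\,\mathbf 1_{\text{the columns of $Y$ are $\Fq$-independent in $(\OO_3/\pi)^\delta/U$}}\big].
\]
Equations~\eqref{eq:double} and~\eqref{eq:gamma3} give the formula for $W(M')$ with
\[
\kappa(\delta,j)=(1-u^\delta)^{\min(j,1)}\,\gamma_\delta(\OO_3,0)\,e(\delta,j)/c_\delta.
\]
In particular $\kappa(0,0)=1$.

It remains to prove that $(1-u^\delta)e(\delta,1)=e(\delta,0)$ for $\delta\geq1$. Let $j\leq1$, and write the preimage of $U$ in $\OO_3^\delta$ as $\pi\Lambda^+$. We may take $\Lambda^+=\pp^{-j}\oplus\OO_3^{\delta-1}$. Apply M\"obius inversion to the space of linear relations among the columns. A given $r$-dimensional space of relations holds with probability $u^{(2\delta-j)r}$. When it does, a change of basis in $\GL_\delta(\OO)$ makes $r$ columns Haar in $\pi\Lambda^+$, and dividing them by $\pi$ does not change $\eta(\det Y)$. Hence
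\[
e(\delta,j)=\sum_{r=0}^\delta(-1)^rq^{\binom r2}{\delta\brack r}_q\,u^{(2\delta-j)r}E_r,
\]
where $E_r$ is the mean of $\eta(\det)$ when $r$ columns are Haar in $\Lambda^+$ and the others are Haar in $\OO_3^\delta$. Put $\Pi(k)=\prod_{l=0}^{\delta-1}(1-u^{k-l})$. For $j=0$ we have $E_r=E_0$, so $e(\delta,0)=E_0\,\Pi(2\delta)$ by the $q$-binomial theorem.

For $j=1$ only the distribution of the first row depends on $r$. The other rows are Haar, so the conditional mean of $\eta(\det)$ given the first row is a constant times $\eta(b)$, where $b$ generates the fractional ideal spanned by that row. For a Haar row, the $\pp$-component of $\eta(b)$ has mean $(1-u^\delta)/(1+u^\delta)$. For the modified row, $b$ has $\pp$-adic valuation $-1$ with probability $1-u^r$, and otherwise the row is Haar. Therefore
\[
E_r=E_0\Big(u^r-(1-u^r)\frac{1+u^\delta}{1-u^\delta}\Big)=E_0\,\frac{2u^r-(1+u^\delta)}{1-u^\delta}.
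\]
Since $\Pi(2\delta)=(1+u^\delta)\Pi(2\delta-1)$, we obtain
\[
(1-u^\delta)e(\delta,1)=E_0\big(2\Pi(2\delta)-(1+u^\delta)\Pi(2\delta-1)\big)=E_0\,\Pi(2\delta)=e(\delta,0).\qedhere
\]
\end{proof}

\section{Applications to fundamental lemmas}\label{sec:applications}
For lattices $M$ and $M^0$ in the same vector space, put
\[
[M:M^0]=\ell(M/(M\cap M^0))-\ell(M^0/(M\cap M^0)).
\]

\subsection{The biquadratic fundamental lemma}
\begin{theorem}\label{thm:fl}
For every regular $P$ we have $\Orb_1(P)=\Orb_0(P;-1)$.
\end{theorem}
\begin{proof}
We prove that $I_1(P)=I_0(P)$ by induction on $\nu=\nu(P)$, for all degrees at once.

Suppose first that $P=P_1P_2$. A lattice $M\subset V_i(P_1)\oplus V_i(P_2)$ is determined by its intersection $M_1$ with the first summand, its projection $M_2$ to the second, and an arbitrary element of $\Hom_{\BB_i}(M_2,V_i(P_1)/M_1)$. Also $\chi(\bar M)=\chi(\bar M_1)\chi(\bar M_2)$. By Lemma~\ref{lem:res},
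\begin{equation}\label{eq:descent}
I_i(P_1P_2)=|\Res(P_1,P_2)|^{-1}I_i(P_1)I_i(P_2).
\end{equation}
This also holds if one of the modules $V_i(P_1)$, $V_i(P_2)$ does not exist, since both sides then vanish. As $\nu(P_1)$ and $\nu(P_2)$ are at most $\nu$, we may assume that $P$ is irreducible.

If $\nu$ is odd, then $\LL_1(P)$ is empty and $I_0(P)=0$ by Lemma~\ref{lem:odd}. If $\nu=0$, then $s$ is a unit of the complete local ring $R$, hence a norm from the \'etale extension $\OO_1\otimes R$. We can then rescale $z$ to a semilinear involution. By Galois descent, $\LL_1(P)$ is in $\Gamma$-equivariant bijection with the set of $R$-stable lattices in $L$. So is $\LL_0(P)$, because $M_+=M_-$.

Now let $\nu>0$ be even. Choose any $M^0_1\in\LL_1(P)$, put $M^0_0=(R,R)$, and define
\[
\mathcal D_i=\{M'\in\LL_i(P):M^0_i\subseteq M',\ M^0_i\not\subseteq zM'\}.
\]
Since $z$ is topologically nilpotent, $\mathcal D_i$ is a set of representatives for the orbits of $z^{\mathbb Z}$ on $\LL_i(P)$. It is finite. For $M'\supseteq M^0_i$ and $N=M'/M_i^0$ we have $\bar N=M'/(zM'+M^0_i)$. Thus $\ell(\bar N)<\nu$ precisely when $M'\in\mathcal D_i$.

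Suppose $\nu(P_g)<\nu$. Then $P$ does not divide $P_g$, so the two are coprime. Since $\ell(\bar M_g)<\nu$, only the members of $\mathcal D_i$ contribute to the sum in Lemma~\ref{lem:res}. Lemma~\ref{lem:weyl} now gives, for every $n$,
\[
\sum_{M'\in\mathcal D_i}G_{i,n}(M'/M^0_i;t)\equiv\int_{\substack{\deg Q=n\\ \nu(Q)<\nu}}\omega(Q)\,I_i(Q)\,t^{\nu(Q)}\,|\Res(P,Q)|^{-1}\,dQ\pmod{t^\nu}.
\]
By the induction hypothesis the right side does not depend on $i$. In the same way, $G_{i,n}(0;t)$ modulo $t^\nu$ does not depend on $i$. Let $n\to\infty$ and apply Proposition~\ref{prop:limit}. We get
\[
Z_0\equiv Z_1\quad\text{and}\quad Z_0S_0\equiv Z_1S_1\pmod{t^\nu},
\]
where
\[
S_i(t)=\sum_{M'\in\mathcal D_i}\chi(\bar N)\,t^{\ell(\bar N)},\qquad N=M'/M^0_i.
\]
The series $Z_i$ are invertible and the polynomials $S_i$ have degree less than $\nu$. Hence $S_0=S_1$.

For $i=0$ and $M'=(M_+,M_-)$ we have $\bar N_+=M_+/(M_-+R)=M_+/M_-$. So $\chi(\bar N)=\chi(\bar M')$ for both values of $i$. This sign is constant on $z^{\mathbb Z}$-orbits, because $z$ replaces $\ell(M_+/M_-)$ by $\nu-\ell(M_+/M_-)$. Let $f$ be the residue degree of $L$. The element $z$ shifts $[M':M_i^0]$ by $\nu$, and a generator of $\Gamma$ shifts it by $2f$. Summing $\chi(\bar M')$ over all $M'$ with $0\leq[M':M^0_i]<2f\nu$ therefore gives
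\[
2f\,S_i(1)=\nu\,I_i(P).
\]
It follows that $I_0(P)=I_1(P)$.
\end{proof}

\begin{remark}
For $K_2\cong K_1$ this is a proof of Guo's theorem~\cite{Guo} that does not use base change.
\end{remark}

\subsection{The linear arithmetic fundamental lemma}
The following formula is due to Li~\cite{Li} for $K_2\cong K_1$ and to Howard and Li~\cite{HL} in general. We state it for trivial level and the unit Hecke function.

\begin{theorem}\label{thm:li}
Suppose a pair of embeddings $K_1,K_2\to D$ has regular invariant $P$. Then $\mathcal Z_1\cap\mathcal Z_2$ has finite length
\[
\Int(P)=\frac{\#\GL_{2n}(\OO/\pi)}{\#\GL_n(\OO_1/\pi)\,\#\GL_n(\OO_2/\pi)}\int_{\GL_{2n}(\OO)}\frac{d^\times g}{|\Res(P,P_g)|},
\]
where $d^\times g$ has total mass one. Equivalently, $\Int(P)=\int|\Res(P,P_g)|^{-1}d\mu_{1,n}$.
\end{theorem}

\begin{remark}
The invariant polynomial in~\cite{HL} is obtained from $P$ by the affine change of variable that moves the roots of $s$ to $0$ and $1$. This divides the resultant by $\pm(\zeta_3-\bar\zeta_3)^{n^2}$, which accounts for the power of the discriminant appearing there.
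\end{remark}

\begin{theorem}\label{thm:afl}
Let $P$ be the regular invariant of a pair of embeddings into $D$, and let $f$ be the residue degree of $L$ over $F$. Then
\[
f\cdot\Int(P)=\frac{d}{dt}\Orb_0(P;t)\Big|_{t=-1}.
\]
\end{theorem}
\begin{proof}
Recall that $P$ is irreducible and $\nu=\nu(P)$ is odd. Put $M^0=(R,R)$. For an integer $B$ and a $\BB_0$-lattice $M$ of rank $n$, let $\Psi_B(M)$ be the number of elements of $\Hom_{\OO[w]}(M_+,L/R)$ whose image has length at most $B$. By~\eqref{eq:plus},
\[
\Psi_B(M)=\sum_{\substack{M'\supseteq M^0\\ [M'_+:R]\leq B}}\#\Sur(M,M'/M^0),
\]
which is a finite sum.

We compare $\Psi_B$ with the inverse resultant. Among monic polynomials $Q$ of degree $n$, the function $\Res(P,Q)$ vanishes only at $Q=P$, and $\nu(Q)=\nu$ for $Q$ near $P$. By compactness, $v(\Res(P,Q))$ is bounded on the set where $\nu(Q)$ is even. If $M$ has invariant $Q$, then every homomorphism $M_+\to L/R$ has image in $Q(w)^{-1}R/R$, which has length $v(\Res(P,Q))$. So for large $B$, Lemma~\ref{lem:res} gives $\Psi_B(M)=|\Res(P,Q)|^{-1}$ whenever $\nu(Q)$ is even.

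When $\nu(Q)$ is odd we have $I_1(Q)=0$ by Theorem~\ref{thm:fl} and Lemma~\ref{lem:odd}. In that case the sum of $\chi(\bar M)\Psi_B(M)$ over $\Gamma\backslash\LL_0(Q)$ also vanishes. Indeed, $\Psi_B(M)$ depends only on $M_+$, and Lemma~\ref{lem:odd} applies to the sum over $M_-$. Combining Theorems~\ref{thm:li} and~\ref{thm:fl} with Lemma~\ref{lem:weyl}, we obtain for all large $B$
\begin{equation}\label{eq:truncated}
\Int(P)=\int\chi(\bar M_g)\Psi_B(M_g)\,d\mu_{0,n}=\sum_{\substack{M'=(M_+,M_-)\supseteq M^0\\ [M_+:R]\leq B}}W(M').
\end{equation}

We claim that, for each fixed $M_-\supseteq R$,
\begin{equation}\label{eq:cancel}
\sum_{M_+}W(M_+,M_-)=0.
\end{equation}
The quotient $M_+/M_-$ runs over all submodules of the $\OO_3$-module $C=s^{-1}M_-/M_-$, which has odd length $\nu$. Put $\delta=\delta_-$. By Proposition~\ref{prop:signed}, the left side of~\eqref{eq:cancel} equals
\[
\kappa(\delta,0)\sum_{M_+}(-1)^{\ell(M_+/M_-)}+\big(\kappa(\delta,2)-\kappa(\delta,0)\big)\sum_{M_+:\,j=2}(-1)^{\ell(M_+/M_-)}.
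\]
The first sum vanishes by Lemma~\ref{lem:odd}. The second term is present only if $K_3$ is a field and $\delta\geq2$. Then $s\equiv(T-c)^2$ modulo $\pi$, so the element $\pi^{-1}(w-c)^{\delta-2}$ lies in $s^{-1}M_-$ and generates a submodule $C_2\subset C$ of length two. We have $j=2$ precisely when $M_+/M_-$ contains $C_2$. So the second sum vanishes by Lemma~\ref{lem:odd} applied to $C/C_2$. This proves the claim.

Sum~\eqref{eq:cancel} over all $M_-\supseteq R$ with $[M_-:R]\leq B$, and subtract the result from~\eqref{eq:truncated}. This leaves
\[
\Int(P)=-\sum_{\substack{M'\supseteq M^0\\ [M_-:R]\leq B<[M_+:R]}}W(M').
\]
There are finitely many $R$-stable lattices up to $\Gamma$. Hence for large $B$, every such lattice $M_-$ with $[M_-:R]>B-\nu$ contains $\pi^{-1}R$. For these lattices the condition $M'\supseteq M^0$ is automatic and $\delta_\pm=0$. Writing $a=\ell(M_+/M_-)$, we get $W(M')=(-1)^a$ and
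\[
\Int(P)=-\sum_{\substack{M'\in\LL_0(P)\\ 0\leq B-[M_-:R]<a}}(-1)^a.
\]
Add these identities for $f$ consecutive values of $B$. As $M'$ runs over one $\Gamma$-orbit, $[M_-:R]$ runs over one residue class modulo $f$, so $B-[M_-:R]$ takes each integer value exactly once. The orbit therefore contributes $a$ terms, and
\[
f\cdot\Int(P)=\sum_{M'\in\Gamma\backslash\LL_0(P)}a\,(-1)^{a-1}=\frac{d}{dt}\Orb_0(P;t)\Big|_{t=-1}.\qedhere
\]
\end{proof}

Both theorems can be stated with the Hall scalar product. Below, $\circ$ denotes plethysm and $M$ runs over the $\Gamma$-orbits of $R$-stable lattices in $L$.

\begin{corollary}\label{cor:hall}
If $P$ is regular and $\nu=\nu(P)$ is even, then
\[
\Orb_1(P)=\sum_M\langle\mathsf F_{M/sM},\,p_2\circ h_{\nu/2}\rangle.
\]
In the situation of Theorem~\ref{thm:afl},
\[
\Int(P)=\frac1f\sum_M\ \sum_{\substack{1\leq k\leq\nu\\ k\text{ odd}}}\langle\mathsf F_{M/sM},\,p_k\cdot(p_2\circ h_{(\nu-k)/2})\rangle.
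\]
\end{corollary}
\begin{proof}
Put $H(X)=\sum_ah_aX^a$. We have $H(X)H(-X)=\sum_m(p_2\circ h_m)X^{2m}$ and $\sum_aa(-1)^{a-1}h_aX^a=H(-X)\sum_{k\geq1}(-1)^{k-1}p_kX^k$. Substitute these identities into~\eqref{eq:hall} and its derivative at $t=-1$.
\end{proof}

\begin{example}
Suppose that $R$ is a maximal order. Then $f$ and $\nu/f$ are odd, and Example~\ref{eg:maximal} gives $\Int(P)=(\nu/f+1)/2$. For $n=1$ and $K_2\cong K_1$ this is the formula of Gross~\cite{Gross} for the endomorphisms of a canonical lifting.
\end{example}

\section{Conclusion}\label{sec:conclusion}
The two theorems rest on the same identity~\eqref{eq:double}. Its limit for large rank gives the fundamental lemma, and its value at rank $\deg P$ gives the derivative. Some related problems remain.

The first concerns other test functions. A general spherical Hecke function weights $g$ by its Smith normal form. Our induction would then need the joint distribution of that form and of $\bar M_g$ when the columns of $g$ are prescribed.

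\begin{question}
Can this joint distribution be computed, so as to prove the conjectures of~\cite{HL} for all spherical Hecke functions?
\end{question}

The second concerns the meaning of Corollary~\ref{cor:hall}. Its left sides are a cardinality and a length, while the terms on the right can have either sign.

\begin{question}
Is there a formula without cancellation for $\Int(P)$ that reflects the scheme structure of $\mathcal Z_1\cap\mathcal Z_2$?
\end{question}

\end{document}
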